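\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Area}{Area}

\title{Recovering a spacetime from extremal surface areas}
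\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every compact region of a strongly causal spacetime of dimension
$n\ge4$ is determined up to isometry by the areas of spacelike extremal surfaces
with boundary in its exterior. There are no assumptions on topology, curvature,
convexity or foliations, and the existence of extremal surfaces entering the
region is not assumed. The data assign to each exterior curve only an unlabelled
set of areas. The result extends to noncompact regions which do not trap light
rays, and to stationary spacetimes with compact spatial interior and arbitrary
trapping. The main geometric step is that every null geodesic segment is a limit
of spacelike extremal annuli.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

C\^arstea, Lassas, Liimatainen and Tzou \cite{CLLT} proved that areas of minimal
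surfaces determine a Riemannian three-manifold which is foliated by such
surfaces. One motivation for their work is the bulk reconstruction problem. There
the unknown is a spacetime, and minimal surfaces are replaced by spacelike
extremal surfaces. In this paper we prove uniqueness for that problem, in an
exterior formulation, for general smooth time-dependent metrics. The surfaces
that we need are not assumed to exist. We construct them from light rays.

Let $(M,g)$ be a smooth connected Lorentzian manifold without boundary, of
signature $(-,+,\dots,+)$ and dimension $n\ge4$. An \emph{extremal surface} is a
smooth spacelike immersion $u:\Sigma\to M$ with zero mean curvature vector, where
$\Sigma$ is a compact connected oriented two-dimensional manifold with nonempty
boundary. We often write $\Sigma$ for the immersion. The surface is
\emph{non-degenerate} if the Dirichlet problem for its Jacobi operator has
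trivial kernel.

\medskip
\noindent\textbf{Exterior problem formulation of area data:}
We compare two such manifolds $(M_1,g_1)$ and $(M_2,g_2)$ with a common
\emph{exterior}. This is a nonempty open set $\Omega\subset M_j$ with smooth
boundary, whose closures in $M_1$ and $M_2$ are identified as manifolds with
boundary, and on which $g_1=g_2$. For example, $\Omega$ may be a collar attached
to the boundary of the unknown region $M_j\setminus\Omega$. The causal type of
$\p\Omega$ is arbitrary. All extremal surfaces below have their boundary in
$\Omega$.

A \emph{curve} is a smooth immersion $\Gamma$ of a closed oriented
one-dimensional manifold, not necessarily connected, into $\Omega$. The data are
the subsets of $\R$ given by
\begin{equation}\label{eq:data}
 \A_j(\Gamma)=\{\Area(\Sigma):\ \Sigma\text{ is a non-degenerate extremal surface
 in }M_j,\ \p\Sigma=\Gamma\}.
\end{equation}
We write $\A_1=\A_2$ if $\A_1(\Gamma)=\A_2(\Gamma)$ for every curve $\Gamma$. The
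data do not say which surface an area belongs to, what its topology is, or how it
continues when $\Gamma$ moves.

For comparison we recall the Riemannian result.

\begin{thmA}[{\cite[Theorem 1.1]{CLLT}}]\label{thm:A}
Suppose that regions in two Riemannian three-manifolds with a common exterior are
foliated by minimal surfaces, and that corresponding leaves have the same
boundary and the same exterior part. If corresponding leaves and their small
minimal perturbations have equal areas, then the two regions are isometric.
\end{thmA}

Our main theorem needs only a causality condition. Strong causality holds, for
instance, in every spacetime with a time function, and so in every globally
hyperbolic one.

\begin{thm}[Recovery of a spacetime]\label{thm:main}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be strongly causal spacetimes of dimension
$n\ge4$ with common exterior $\Omega$, and let $M_1\setminus\Omega$ and
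$M_2\setminus\Omega$ be compact. If $\A_1=\A_2$, then there is an isometry
\[
 F:(M_1,g_1)\to(M_2,g_2),\qquad F|_\Omega=\Id.
\]
\end{thm}

Without compactness or causality we have the following local version.

\begin{thm}\label{thm:local}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be any Lorentzian manifolds of dimension $n\ge4$
with common exterior $\Omega$. If $\A_1=\A_2$, then there are open sets $W_j$ with
$\Omega\subset W_j\subset M_j$ and an isometry $F:W_1\to W_2$ with
$F|_\Omega=\Id$. The closure of $W_j$ contains every extremal surface of $M_j$
with boundary in $\Omega$, and every null geodesic segment of $M_j$ with both
endpoints in $\Omega$.
\end{thm}

In holography the unknown region is a timelike cylinder and is not compact. We
treat two classes of such regions.

\begin{defi*}
The pair $(M,\Omega)$ is \emph{non-trapping} if every inextendible null geodesic
through a point of $M\setminus\Omega$ meets $\Omega$ both before and after that
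point. It is \emph{stationary with compact interior} if $M=\R\times N$ and
$\Omega=\R\times\omega$, where $N\setminus\omega$ is compact, $\p_t$ is a timelike
Killing field and the slices $\{t\}\times N$ are spacelike.
\end{defi*}

Non-trapping is a condition on light rays only. In the stationary case light rays
may be trapped, even on a set of positive measure.

\begin{thm}\label{thm:global}
Suppose that each of the pairs $(M_1,\Omega)$ and $(M_2,\Omega)$ is either
non-trapping, or stationary with compact interior. If $\A_1=\A_2$, then there is
an isometry $F:M_1\to M_2$ with $F|_\Omega=\Id$.
\end{thm}

In particular, every compact Riemannian manifold with boundary of dimension at
least three is determined by the extremal surfaces of its static spacetime.

\begin{cor}\label{cor:riem}
Let $(N_1,h_1)$ and $(N_2,h_2)$ be connected Riemannian manifolds of dimension at
least three with a common exterior $\omega$ whose complements are compact. If the
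spacetimes $(\R\times N_j,-dt^2+h_j)$ have the same area data for curves in
$\R\times\omega$, then there is an isometry $N_1\to N_2$ which is the identity on
$\omega$.
\end{cor}

\subsection{Motivation}
Ryu and Takayanagi \cite{RT} proposed that entanglement entropies of a conformal
field theory are areas of minimal surfaces in a static slice of the bulk. Hubeny,
Rangamani and Takayanagi \cite{HRT} extended the proposal to time-dependent
states by using spacelike extremal surfaces of codimension two. For $n=4$ these
have the dimension considered here. The bulk reconstruction problem asks whether
their areas determine the spacetime metric.

Bao, Cao, Fischetti and Keeler \cite{BCFK} argued that this is so, for $n\ge4$,
in a region foliated by extremal discs which can be shrunk to a boundary point.
They point out that their argument uses unproved assumptions; see also
\cite{Ch}. They also note that foliations can fail to exist. Surfaces of least
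area can miss whole regions even in static spacetimes \cite{shadows}. One must
therefore ask both what an extremal surface determines and where extremal
surfaces go.

The problem is a Lorentzian version of the generalized boundary rigidity problem
of Alexakis, Balehowsky and Nachman \cite{ABN}. For the linear wave equation,
known results on time-dependent metrics require substantial restrictions; see
\cite{ORS} and its references. Theorem~\ref{thm:main} is closer in scope to the
results for nonlinear waves which began with \cite{KLU}, although the equation
used here is elliptic.

\subsection{Novelty of the results}
The closest earlier works are \cite{BCFK} in Lorentzian signature and
\cite{ABN,CLT,CLLT,BLST,ALLS} in Riemannian signature.

\textbf{No existence or foliation assumptions.}
The works just listed either recover a single given surface or work under
hypotheses which provide a family of surfaces through the unknown region. We show
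that every null geodesic segment is a limit of spacelike extremal annuli
(Proposition~\ref{prop:ray}). Conjugate points and self-intersections are
allowed. This has no Riemannian counterpart, since a long minimal surface with
boundary only at its ends cannot stay in a thin tube around a geodesic.

\textbf{Unknown topology and no curvature assumptions.}
The manifolds are not assumed to be diffeomorphic. We use no field equation,
energy condition, analyticity or smallness. The full metric is recovered,
including its conformal factor.

\textbf{Unlabelled data.}
The hypothesis of \cite{CLLT} matches the surfaces in the two manifolds, together
with their exterior parts and their branches of perturbations. We derive such a
matching from the sets \eqref{eq:data}.

\textbf{Method.}
We first recover the Jacobi operator of a surface and then the metric near the
surface. This outline, including the use of \cite{AGTU} and of tilted surfaces,
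is that of \cite{BCFK}. Here it is carried out for surfaces of unknown topology
and conformal structure, with an indefinite normal bundle. Catenoidal necks then
show that the isometries found along different surfaces agree. The annuli come
from the Penrose limit \cite{Pe}, in which the extremal surface equation becomes
linear in light-cone gauge, as it does for strings in plane waves \cite{HS}.

\textbf{Scope.}
We use all non-degenerate immersed extremal surfaces, including those with many
boundary components. We do not claim that surfaces of least area suffice. Our
surfaces have codimension two only when $n=4$, and we prove no stability estimate.

\section{The extremal surface equation and the area data}\label{sec:data}

\subsection{The Jacobi equation}
Let $u:\Sigma\to M$ be an extremal surface. Its normal bundle $N\Sigma$ has rank
$m=n-2\ge2$, a Lorentzian fibre metric and a metric connection $\nabla$. The
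linearized mean curvature is the Jacobi operator
\begin{equation}\label{eq:jacobi}
 L=\Delta+\V,\qquad
 \V v=\sum_{i,k}g(A(e_i,e_k),v)A(e_i,e_k)+\sum_i(R(v,e_i)e_i)^\perp .
\end{equation}
Here $\Delta=\operatorname{tr}\nabla^2$, $A$ is the second fundamental form, $R$
is the ambient curvature and $(e_1,e_2)$ is an orthonormal tangent frame. Smooth
solutions of $Lv=0$ are called Jacobi fields. The operator is formally symmetric
for the indefinite pairing $\int_\Sigma g(v,w)$. Its principal part is scalar and
elliptic. Hence its Dirichlet problem is Fredholm of index zero, and unique
continuation holds from open sets and from Cauchy data \cite{Ar}. We write $\nu$
for the outward unit conormal. Norms are taken in an auxiliary positive definite
metric, and $0<\alpha<1$ is fixed.

The following form of Runge approximation is standard; compare \cite{Wh,BLST}.

\begin{lem}\label{lem:runge}
Let $p$ be an interior point of an extremal surface $\Sigma$.
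\begin{enumerate}
\item[(a)] $L$ has a right inverse, bounded from $C^{0,\alpha}$ to $C^{2,\alpha}$
and from $L^3$ to $W^{2,3}$, which produces boundary values in a fixed
finite-dimensional space of smooth sections.
\item[(b)] Every $k$-jet at $p$ which satisfies $Lv=0$ up to order $k-2$ is the
jet of a Jacobi field. In particular, $1$-jets can be prescribed freely.
\item[(c)] Every $k$-jet near that of $\Sigma$ at $p$ which satisfies the extremal
surface equation up to order $k-2$ is the jet of an extremal surface
$C^\infty$-close to $\Sigma$. This remains true for nearby members of a smooth
family of ambient metrics.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be the Dirichlet kernel. The image under $L$ of the sections with zero
boundary values is the annihilator of $K$. If $w\in K$ annihilates the image of
all smooth sections, Green's formula gives $\nabla_\nu w=0$, so $w=0$. This proves
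(a).

Let $T$ be a distribution of order at most $k$, supported at $p$, which
annihilates all Jacobi fields. It annihilates $K$, so $T=Lw$ with
$w|_{\p\Sigma}=0$. By Green's formula $\nabla_\nu w$ annihilates the boundary
values of Jacobi fields, and these form the annihilator of $\nabla_\nu K$. After
subtracting an element of $K$ we thus have $\nabla_\nu w=0$. By unique
continuation $w$ is supported at $p$, and by ellipticity its order is at most
$k-2$. So $T$ annihilates every jet in (b), which proves (b).

The formal solutions in (c) form a manifold whose tangent space consists of the
jets in (b). Thus (c) follows from (a), (b) and the implicit function theorem for
normal graphs. The boundary values stay in a finite-dimensional space of smooth
sections, so Schauder estimates give smoothness and closeness in $C^\infty$.
\end{proof}

Suppose that $\Sigma$ is non-degenerate. By the implicit function theorem, each
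curve $\Gamma$ near $\p\Sigma$ bounds an extremal surface $\Sigma^\Gamma$ near
$\Sigma$, unique up to parametrization. It is non-degenerate, depends continuously
on $\Gamma$ in $C^\infty$, and is smooth along smooth families of curves. We call
this family the \emph{branch} of $\Sigma$ and write
$\A_\Sigma(\Gamma)=\Area(\Sigma^\Gamma)$.

\subsection{Non-degenerate surfaces}
In Riemannian signature a small shrinking makes a surface non-degenerate, because
Dirichlet eigenvalues are monotone. That argument is not available for an
indefinite normal bundle. We cut holes instead.

\begin{prop}\label{prop:nondeg}
Let $\Sigma$ be an extremal surface, and let $U_0$ be a nonempty open subset of
its interior which is mapped into $\Omega$. There are extremal surfaces,
arbitrarily $C^\infty$-close to $\Sigma$, which become non-degenerate when
finitely many disjoint discs are removed from $U_0$.
\end{prop}

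\begin{proof}
Call a line subbundle of $N\Sigma$ over a nonempty open set \emph{exceptional} if
it is null and parallel and its sections $\ell$ satisfy $g(\V\ell,\ell)=0$.

\emph{Step 1. After a small perturbation, there is no exceptional line bundle
over any open subset of some neighbourhood $U\subset U_0$ of a given point
$q\in U_0$.}
The sections of an exceptional line bundle satisfy
\[
 E_k(\ell):=g\big((\Delta^k\V)\ell,\ell\big)=0,\qquad k=0,1,2,\dots
\]
Write the surface near $q$ as a graph over its tangent plane, in coordinates
which are orthonormal at $q$, and keep its $1$-jet at $q$ fixed. The equation
determines the Laplacian of the $k$th homogeneous Taylor term from the lower
terms. So the formal solutions are parametrized polynomially by
$c_2,c_3,\dots$, where $c_k$ is an arbitrary harmonic homogeneous polynomial of
degree $k$ with values in $N_q\Sigma$.

The Simons identity expresses $\Delta A$ without derivatives of $A$. Together with
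the commutation formulas, it expresses $\Delta\nabla^jA$ through derivatives of
$A$ of order at most $j$. By induction from \eqref{eq:jacobi}, $E_k(\ell)$ contains
derivatives of $A$ of order at most $k$, and its part which is quadratic in
$\nabla^kA$ is $2^k|g(\nabla^kA,\ell)|^2$. At $q$ it follows that $E_k(\ell)$ is a
polynomial in $\ell,c_2,\dots,c_{k+2}$. For every fixed $\ell\ne0$ and
$c_2,\dots,c_{k+1}$, it is a nonzero polynomial in $c_{k+2}$.

For fixed $\ell$, the equations $E_0=\dots=E_{n-4}=0$ therefore define an
algebraic set of codimension at least $n-3$ in the space of jets of order $n-2$.
The null directions in $N_q\Sigma$ form a sphere of dimension $n-4$. Hence the
jets for which the equations have a null solution form a semialgebraic set of
positive codimension. By Lemma~\ref{lem:runge}(c) we can perturb $\Sigma$ so that
there is no null solution at $q$. By compactness of the sphere there is none at
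nearby points. This proves Step~1.

We take $U$ to be a small square in isothermal coordinates $y$. A conformal change
of the induced metric only multiplies $\Delta$ by a positive function. After
multiplying $L$ and $\V$ by the same function, we may assume that the metric is
Euclidean near $\ol U$.

\emph{Step 2. There is a positive $\chi\in C^\infty(\ol U)$, extended by zero, such
that $L-\chi$ has trivial Dirichlet kernel.}
Choose $\chi$ for which the kernel has the least dimension, and suppose that it
contains $v\ne0$. For $\psi\in C_c^\infty(U)$ and small $t$, the kernel of
$L-\chi-t\psi$ has the same dimension. So $v$ extends to a smooth family $v_t$ of
kernel elements, and $w=\p_tv_t|_{t=0}$ solves
\begin{equation}\label{eq:w}
 (L-\chi)w=\psi v,\qquad w|_{\p\Sigma}=0.
\end{equation}
Pairing with $v$ gives $\int\psi\,g(v,v)=0$ for all $\psi$. Thus $g(v,v)=0$ on $U$.
The same reasoning applies to $v_t$ and to every other kernel element. By
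differentiation and polarization, $g(v,w)=0$ on $U$ for every solution $w$ of
\eqref{eq:w}. Taking the Laplacian of these two identities gives
\begin{equation}\label{eq:null}
 g(\nabla v,\nabla v)=g(\V v,v),\qquad g(\nabla v,\nabla w)=g(\V v,w)
 \qquad\text{on }U .
\end{equation}
By linearity we may take $\psi=\eta e^{i\tau\xi\cdot y}$, where $|\xi|=1$ and the
cutoff $\eta$ equals one near a given point. The usual recursion in powers of
$\tau^{-1}$ solves \eqref{eq:w} to all orders, and the Fredholm estimate corrects
the result to an exact solution. Near the point,
\[
 w=-\tau^{-2}e^{i\tau\xi\cdot y}
 \big(v+2i\tau^{-1}\nabla_\xi v+O_{C^1}(\tau^{-2})\big).
\]
Insert this in \eqref{eq:null} and use $g(\nabla_\xi v,v)=0$. The terms of order
$\tau^{-2}$ give
\[
 g(\nabla v,\nabla v)-2g(\nabla_\xi v,\nabla_\xi v)=g(\V v,v).
\]
Hence $g(\nabla_\xi v,\nabla_\xi v)=0$ for all $\xi$, and $g(\V v,v)=0$. In a
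Lorentzian space, orthogonal null vectors are proportional. So $v$ spans an
exceptional line bundle where it is nonzero. By unique continuation it is nonzero
somewhere in $U$. This contradicts Step~1.

\emph{Step 3. Small holes reproduce the potential $\chi$.}
This is the construction of Cioranescu and Murat \cite{CM}. Divide $U$ into
squares of side $\delta$ with centres $y_k$. Remove the discs $B(y_k,r_k)$, where
$\log(\delta/2r_k)=2\pi/(\chi(y_k)\delta^2)$. Let $\beta_\delta$ be zero on these
discs, one outside the discs $B(y_k,\delta/2)$, and harmonic in between. Then
$\beta_\delta\to1$ weakly in $H^1$. If $\zeta\in H^1$ vanishes on the holes and
$\zeta_k$ is its mean over $\p B(y_k,\delta/2)$, then
\begin{equation}\label{eq:cap}
 \int\nabla\beta_\delta\cdot\nabla\zeta=\sum_k\chi(y_k)\delta^2\zeta_k
 =\int\chi\zeta+O(\delta)\norm{\zeta}_{H^1}.
\end{equation}
Suppose that the perforated surfaces are degenerate for a sequence $\delta\to0$.
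Take kernel elements $v_\delta$ of unit $L^2$ norm and extend them by zero. They
are bounded in $H^1_0(\Sigma)$ by G\aa rding's inequality, so a subsequence
converges weakly to some $v\ne0$. Test the components of $Lv_\delta=0$ against
$\beta_\delta\varphi$ with $\varphi$ smooth, and apply \eqref{eq:cap} to the
components of $\varphi v_\delta$. In the limit $(L-\chi)v=0$, which contradicts
Step~2.
\end{proof}

\subsection{From sets of areas to Cauchy data}
Non-degenerate extremal surfaces $\Sigma_1$ in $M_1$ and $\Sigma_2$ in $M_2$ are
\emph{matched} if they have the same boundary and $\A_{\Sigma_1}=\A_{\Sigma_2}$
near that curve. A single surface is matched if it belongs to such a pair. This is
an open condition along a branch. From now on we assume $\A_1=\A_2$.

\begin{lem}\label{lem:dense}
Let $u:\Sigma\to M_j$ be an extremal surface and let $Z\subset\Sigma$ be a finite
union of smooth paths. There are matched surfaces $u_i$, defined on $\Sigma$ with
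finitely many interior discs removed, such that $u_i\to u$ in $C^\infty$ on a
neighbourhood of $Z$.
\end{lem}

\begin{proof}
Let $j=1$. By Proposition~\ref{prop:nondeg}, with $U_0$ away from $Z$, we may
assume that $\Sigma$ is non-degenerate. Let $\mathcal N$ be a nonempty open set of
curves on which its branch is defined. It suffices to find $\Gamma\in\mathcal N$
for which $\Sigma^\Gamma$ is matched.

There are countably many diffeomorphism types of surfaces with the given boundary.
For each type, the immersions into $M_2$ form a second countable space. Hence
countably many branches, with open domains $\mathcal N_k$ and continuous area
functions $a_k$, contain all non-degenerate extremal surfaces of $M_2$ with
boundary in $\mathcal N$. By hypothesis the locally closed sets
\[
 \{\Gamma\in\mathcal N\cap\mathcal N_k:\ \A_\Sigma(\Gamma)=a_k(\Gamma)\}
\]
cover $\mathcal N$. By Baire's theorem one of them has an interior point.
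\end{proof}

\begin{lem}\label{lem:cauchy}
Matched surfaces coincide on a collar $\mathcal O$ of their boundary. Jacobi
fields on them with the same boundary values agree on $\mathcal O$.
\end{lem}

\begin{proof}
The first variation formula reads $d\A_\Sigma(\Gamma)X=\int_\Gamma g(X,\nu)\,ds$
for every vector field $X$ along $\Gamma$. So $\Sigma_1^\Gamma$ and
$\Sigma_2^\Gamma$ have the same conormal for all $\Gamma$ near the common boundary.
Near that boundary they are graphs in $\Omega$ with the same Cauchy data. The
graph equation has a scalar elliptic principal part, so unique continuation shows
that they coincide on a collar, of size independent of $\Gamma$. Differentiating
with respect to $\Gamma$ gives the second statement.
\end{proof}

\section{Recovery of the Jacobi operator}\label{sec:linear}

In this section we prove the following.

\begin{prop}\label{prop:linear}
Let $\Sigma_1$ and $\Sigma_2$ be matched. There are a conformal diffeomorphism
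$J:\Sigma_1\to\Sigma_2$ and a fibrewise isometry $\Theta:N\Sigma_1\to N\Sigma_2$
covering $J$, both equal to the identity on $\mathcal O$, such that
$v_2\circ J=\Theta v_1$ whenever $v_1,v_2$ are Jacobi fields with the same boundary
values.
\end{prop}

A compact Riemann surface with nonempty boundary lies in a slightly larger open
one, which has a holomorphic function $z$ without critical points \cite{GN}. We
use the area element of $|dz|^2$ and a trivialization of $N\Sigma\otimes\mathbb C$.
With $U=(v,\nabla_{\bar z}v)$, the equation $Lv=0$ is equivalent to
\begin{equation}\label{eq:dirac}
 \D U:=\diag(\p_{\bar z},\p_z)U+QU=0,
\end{equation}
where $Q$ is a smooth $2m\times2m$ matrix function. For compactly supported $f$
and real $\psi$, integration by parts gives
\[
 \tfrac12\int\Delta\psi\,|e^\psi f|^2\le\norm{e^\psi\p_{\bar z}f}_{L^2}^2 ,
\]
and the same holds with $\p_z$. So there is a constant $C_0>0$ such that
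\begin{equation}\label{eq:carleman}
 \norm{e^\psi U}_{L^2}\le\norm{e^\psi\D U}_{L^2}
 \qquad\text{if $\Delta\psi\ge C_0$ and $U$ has compact support.}
\end{equation}
This also holds for $\D^*$. By duality, if $\Delta\psi\ge C_0$, the equation
$\D E=f$ has a solution with $\norm{e^{-\psi}E}_{L^2}\le\norm{e^{-\psi}f}_{L^2}$.

\subsection{The conformal structure}
For scalar Schr\"odinger operators, the idea of recovering harmonic functions from
exponentially growing solutions is due to \cite{CLT}. We give a version for
systems.

\begin{lem}\label{lem:harm}
Let $\varphi_j$ be real harmonic functions on $\Sigma_j$ with the same smooth
boundary values. Then $\varphi_1=\varphi_2$ on $\mathcal O$.
\end{lem}

\begin{proof}
Otherwise, after a change of sign, $\varphi_1\ge\varphi_2+c$ with $c>0$ on an
interior coordinate disc $B_{2r}\subset\mathcal O$ with centre $q$. Write
$\varphi_1=\operatorname{Re}\Phi$ there, with $\Phi$ holomorphic. Substituting
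$U^0=(e^{\tau\Phi}a,e^{\tau\ol\Phi}b)$ in \eqref{eq:dirac} gives a system of the
same form for $(a,b)$. The entries of $Q$ are only multiplied by factors of
modulus one. If $r$ is small, independently of $\tau$, a Neumann series in the
Cauchy transform gives a solution on $B_{2r}$ with $\frac12\le|(a,b)|\le2$.

Let $\eta\in C_c^\infty(B_{2r})$ equal one on $B_r$. Extend $\varphi_1$ smoothly,
fix $\delta>0$, and put $\psi=\tau(\varphi_1+\delta|z-z(q)|^2)$. For large $\tau$
we have $\Delta\psi\ge C_0$ on a neighbourhood of $\Sigma_1$. There we solve
$\D E=\D(\eta U^0)$ with $\norm{e^{-\psi}E}_{L^2}\le Ce^{-\tau\delta r^2}$. Then
$U=\eta U^0-E$ is a smooth solution on $\Sigma_1$, and for large $\tau$
\[
 \norm{e^{-\tau\varphi_1}U}_{L^2(B_{r/2})}\ge c',\qquad
 \norm{e^{-\tau\varphi_1}U}_{L^2(\Sigma_1)}\le Ce^{C_1\delta\tau}.
\]
Here $c'>0$, and $C_1=\max|z-z(q)|^2$ does not depend on $\delta$.

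By Lemma~\ref{lem:cauchy} there is a solution $\tilde U$ of the system on
$\Sigma_2$ which equals $U$ on $\mathcal O$, up to a fixed change of frame. Choose
a thinner collar $\mathcal O_\delta$, disjoint from $B_{r/2}$, on which
$|\varphi_1-\varphi_2|\le\delta$. Cut off $\tilde U$ inside $\mathcal O_\delta$ and
apply \eqref{eq:carleman} on $\Sigma_2$ with $\psi=-\tau\varphi_2+C_0|z|^2$. We
obtain
\[
 c''e^{c\tau}\le\norm{e^{-\tau\varphi_2}\tilde U}_{L^2(B_{r/2})}
 \le C_\delta\norm{e^{-\tau\varphi_2}\tilde U}_{L^2(\mathcal O_\delta)}
 \le C'_\delta e^{(C_1+1)\delta\tau}
\]
with $c''>0$. This is false for small $\delta$ and large $\tau$.
\end{proof}

Thus the Laplacians of $\Sigma_1$ and $\Sigma_2$ have the same
Dirichlet-to-Neumann map. By the theorem of Lassas and Uhlmann \cite{LU}, see also
\cite[Theorem 1.1]{CLT}, there is a conformal diffeomorphism
$J:\Sigma_1\to\Sigma_2$ fixing the boundary pointwise. It is the identity on
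$\mathcal O$ by uniqueness for holomorphic maps.

\subsection{The normal bundle}
We use the following result of Albin, Guillarmou, Tzou and Uhlmann. It is the
proposition on $\bar\p$-systems in the introduction of \cite{AGTU}, with
$(0,1)$-forms trivialized by $d\bar z$. It requires no symmetry of the potentials.

\begin{thmA}[\cite{AGTU}]\label{thm:B}
Let $\D_1,\D_2$ be operators of the form \eqref{eq:dirac}, with smooth matrices
$Q_1,Q_2$, on a compact connected Riemann surface with nonempty boundary. Suppose
that their $H^1$ solutions have the same set of boundary values. Then there are
invertible $m\times m$ matrix functions $\Theta,\Theta'$ of class $C^1$, equal to
the identity on the boundary, such that $\diag(\Theta,\Theta')$ maps the solutions
of $\D_1$ to those of $\D_2$.
\end{thmA}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Identify the surfaces by $J$. The two normal bundles glue to a real bundle on the
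double of the surface. The first Chern class of its complexification is
$2$-torsion and hence zero. So the complexified normal bundles have
trivializations which agree on the boundary.

By Lemma~\ref{lem:cauchy} and the density of smooth solutions,
Theorem~\ref{thm:B} applies. It gives $v_2=\Theta v_1$ for Jacobi fields with the
same boundary values. Real Jacobi fields span every interior fibre. Hence $\Theta$
is real, is smooth in the interior, and is the identity on $\mathcal O$.

Write $\Theta^{-1}\nabla^{(2)}\Theta=\nabla^{(1)}+\beta$, where $\nabla^{(j)}$ is
the normal connection of $\Sigma_j$. Multiply $L_1$ and $L_2$ by their conformal
factors, so that they have the same principal part. Then
$\Theta^{-1}L_2\Theta-L_1$ is a first order operator with leading part
$2\sum_i\beta_i\nabla^{(1)}_i$, and it annihilates all Jacobi fields of $\Sigma_1$.
Their $1$-jets are arbitrary, so $\beta=0$. Thus $\Theta$ is parallel. It is an
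isometry on $\mathcal O$, and therefore everywhere.
\end{proof}

\section{Construction of the bulk isometry}\label{sec:bulk}

\subsection{Isometries along one surface}
A \emph{continuation} along $u:\Sigma\to M_1$ assigns to each $p\in\Sigma$ a germ
$\phi_p$ at $u(p)$ of a local isometry into $M_2$. We require that locally in $p$
these are germs of a single map, and that $\phi_p=\Id$ for $p\in\p\Sigma$. A local
isometry of a connected set is determined by its $1$-jet at one point. Hence a
continuation is unique if it exists.

\begin{prop}\label{prop:cont}
If $u_1:\Sigma_1\to M_1$ and $u_2:\Sigma_2\to M_2$ are matched, there is a
continuation along $\Sigma_1$ with $\phi_p(u_1(p))=u_2(J(p))$. The inverse germs
form a continuation along $\Sigma_2$.
\end{prop}

\begin{proof}
Fix an interior point $p$. Choose a smooth family of curves $\Gamma_t$, with $t$ in
a small ball $T\subset\R^d$ and $\Gamma_0=\p\Sigma_1$, whose Jacobi fields at $t=0$
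span all $1$-jets at $p$. Let $J_t$ and $\Theta_t$ be given by
Proposition~\ref{prop:linear} for the surfaces $\Sigma_j^{\Gamma_t}$.

The maps $J_t$ are smooth in $t$. Indeed, choose finitely many boundary functions
whose harmonic extensions embed $\Sigma_2$ in a Euclidean space. Their harmonic
extensions $h_j(t)$ to $\Sigma_j^{\Gamma_t}$ are smooth in $t$, and
$J_t=h_2(t)^{-1}\circ h_1(t)$ for small $t$.

Parametrize both families by $Z=T\times\Sigma_1$, using $J_t$ for the second one.
This gives maps $u_j:Z\to M_j$. For $\zeta\in TZ$ let $\vartheta_j(\zeta)$ be the
normal part of $du_j\zeta$. The sections $\vartheta_j(\p_{t_i})$, $j=1,2$, are
Jacobi fields with equal boundary values, so
\begin{equation}\label{eq:theta}
 \vartheta_2=\Theta_t\vartheta_1 .
\end{equation}
In particular the distribution $\mathcal C=\ker\vartheta_j$ is the same for
$j=1,2$. Near $(0,p)$, the map which sends a point of $Z$ to the corresponding
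tangent plane is a submersion into the bundle of two-planes of $M_j$. This holds
for $j=1$ by the choice of the family, and for $j=2$ by \eqref{eq:theta}.

We claim that $\mathcal C$ determines $\ker du_j$. This is B\"acklund's classical
argument; see \cite{Ol}. Use coordinates $(y,\sigma)\in\R^2\times\R^m$ on $M_j$,
and describe a plane by its slope $\pi\in\operatorname{Hom}(\R^2,\R^m)$. Then
$\mathcal C=\ker(d\sigma-\pi\,dy)$, and $(dy,d\pi)$ is surjective on $\mathcal C$.
The Lie bracket induces a form on $\mathcal C$ with values in
$TZ/\mathcal C\cong\R^m$, namely
\[
 B(\zeta,\zeta')=d\pi(\zeta)\,dy(\zeta')-d\pi(\zeta')\,dy(\zeta).
\]
If $dy(\zeta)\ne0$, then $B(\zeta,\cdot)$ has rank $m\ge2$. If $dy(\zeta)=0$, its
rank is that of $d\pi(\zeta)$. Thus $\ker du_j=\mathcal C\cap\ker dy$ is the span of
the vectors $\zeta\in\mathcal C$ for which $B(\zeta,\cdot)$ has rank at most one.
This proves the claim.

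It follows that $u_2=\phi\circ u_1$ near $(0,p)$ for a local diffeomorphism $\phi$.
Let $P$ be a tangent plane of a surface in the first family. By \eqref{eq:theta},
$d\phi$ induces an isometry on $TM_1/P\cong P^\perp$. Equivalently, the dual metrics
of $g_1$ and $\phi^*g_2$ agree on the covectors which annihilate $P$. At each point
near $u_1(p)$ the planes $P$ fill an open set, and so do these covectors. Two
quadratic forms which agree on an open set are equal. Hence $\phi^*g_2=g_1$.

For $p'$ near $p$, the differential of $\phi$ at $u_1(p')$ is $dJ$ on the tangent
plane and $\Theta$ on the normal space. So the germs $\phi_p$ do not depend on the
chosen family, fit together, and equal the identity on $\mathcal O$.
\end{proof}

We will use the usual stability of continuation along paths. Let $c$ be a path in
a matched surface from its boundary to $p$, and let $\phi$ represent $\phi_p$. Let
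$c'$ be a path in another matched surface, also starting at the boundary, whose
image in $M_1$ is uniformly close enough to that of $c$. Then the germ at the end
of $c'$ is also a germ of $\phi$. To see this, cover $c$ by the domains of finitely
many representatives and use uniqueness in each of them.

\subsection{Compatibility of different surfaces}
Two surfaces may cross at a point which cannot be joined to $\Omega$ within their
intersection. To compare their continuations we join them by a neck. Call two
planes $P,P'\subset T_xM$ \emph{adjacent} if $P+P'$ is a spacelike
three-dimensional space.

\begin{prop}\label{prop:neck}
Let $\Sigma_+$ and $\Sigma_-$ be extremal surfaces, possibly two copies of the same
one. Suppose that interior points $p_\pm\in\Sigma_\pm$ have the same image $x$ and
the same tangent plane $P$, and let $P'$ be adjacent to $P$. For small $\eps>0$
there are extremal immersions $S_\eps$ of the connected sum of $\Sigma_+$ and
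$\Sigma_-$ at $p_\pm$ with the following properties as $\eps\to0$. The neck shrinks
to $x$, the two remaining parts converge uniformly to $\Sigma_\pm$, and the tangent
planes at suitable points $q_\eps$ of the neck converge to $P'$.
\end{prop}

The proof is in Appendix~\ref{app:neck}. Let $W_j\subset M_j$ be the set of images
of interior points of matched surfaces. It is open by Lemma~\ref{lem:runge}(c).

\begin{prop}\label{prop:bulk}
We have $\Omega\subset W_j$, and there is an isometry $F:W_1\to W_2$ with
$F|_\Omega=\Id$.
\end{prop}

\begin{proof}
Suppose that two matched surfaces pass through $x\in W_1$. Let $\phi$ and $\phi'$
represent the resulting germs on a connected neighbourhood $O$ of $x$. We show that
$\phi=\phi'$.

Let $\mathcal P_\phi$ be the set of tangent planes of matched surfaces at interior
points which lie over $O$ and at which the continuation is a germ of $\phi$. Define
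$\mathcal P_{\phi'}$ in the same way. These sets are open in the bundle of spacelike
two-planes, by Lemma~\ref{lem:runge}(c) and stability.

Let $P\in\mathcal P_\phi$ and let $P'$ be adjacent to $P$. Apply
Proposition~\ref{prop:neck} to two copies of a surface which realizes $P$. Then use
Lemma~\ref{lem:dense} to approximate $S_\eps$ by matched surfaces along a path from
its boundary to $q_\eps$. By stability the germ at the end of this path is a germ
of $\phi$. Hence $P'\in\ol{\mathcal P_\phi}$. If $P_i\to P$, we can choose planes
$P_i'\to P'$ adjacent to $P_i$. So $\ol{\mathcal P_\phi}$ contains every plane
adjacent to one of its elements.

Any two spacelike planes in $T_xM_1$ are joined by a chain of adjacent planes. This
is clear inside one spacelike hyperplane. Moreover, any two spacelike hyperplanes
contain a common plane, because $n\ge4$. Thus $\ol{\mathcal P_\phi}$ contains all
spacelike planes at $x$. Since $\mathcal P_{\phi'}$ is open and contains one of
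them, there is a plane in $\mathcal P_\phi\cap\mathcal P_{\phi'}$.

This plane is realized by two surfaces, with germs $\phi$ and $\phi'$ respectively.
Join them by Proposition~\ref{prop:neck}. In $S_\eps$ take two paths from the
boundary to $q_\eps$, one through each half, and approximate $S_\eps$ along them by
a matched surface. By stability, the germ of its continuation at $q_\eps$ is a germ
of both $\phi$ and $\phi'$. Hence $\phi=\phi'$.

The germs therefore define a local isometry $F:W_1\to M_2$. By
Proposition~\ref{prop:cont} its image lies in $W_2$, and the map constructed in the
same way from $W_2$ is its inverse.

Finally, let $x\in\Omega$. Dilations about $x$ deform the metric smoothly to the
Minkowski metric, in which a flat spacelike disc is non-degenerate. By
Lemma~\ref{lem:runge}(c) there is a small non-degenerate extremal disc in $\Omega$
through $x$. It is matched with itself, and its continuation is the identity.
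\end{proof}

\section{Extremal surfaces along light rays and proof of the local theorem}
\label{sec:rays}

We now construct the surfaces which carry the data through the unknown region.

\begin{prop}\label{prop:ray}
Let $\gamma:[0,1]\to M$ be a nonconstant null geodesic in a Lorentzian manifold of
dimension $n\ge4$. For small $\eps>0$ there are spacelike immersions
$u_\eps:[0,1]\times S^1\to M$ with zero mean curvature such that
\[
 u_\eps(s,\theta)\to\gamma(s)\quad\text{in }C^\infty\text{ as }\eps\to0.
\]
\end{prop}

\begin{proof}
\emph{The Penrose limit.}
Choose a parallel frame $\dot\gamma,\underline\ell,e_1,\dots,e_m$ along $\gamma$.
Here $\underline\ell$ is null, $g(\dot\gamma,\underline\ell)=1$, and the $e_a$ are
orthonormal and orthogonal to $\dot\gamma$ and $\underline\ell$. The map
\[
 \Psi(s,r,y)=\exp_{\gamma(s)}\Big(r\underline\ell+\sum_ay^ae_a\Big)
\]
is a local diffeomorphism near the axis $\{r=0,\ y=0\}$. On the axis
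$\Psi^*g=2\,ds\,dr+|dy|^2$, and the first derivatives of its coefficients vanish.
Put $\delta_\eps(s,r,y)=(s,\eps^2r,\eps y)$. By Taylor's formula, the metrics
$g_\eps=\eps^{-2}\delta_\eps^*\Psi^*g$ extend smoothly to $\eps=0$ on every compact
set. The limit is the plane wave
\[
 g_0=2\,ds\,dr+\big(K(s)y\cdot y\big)\,ds^2+|dy|^2,
\]
where $K(s)$ is a smooth symmetric matrix.

\emph{An extremal annulus in the plane wave.}
Fix $\lambda>0$ with $\lambda^2>\max\norm{K(s)}$, and let
$\theta\in\R/(2\pi\lambda^{-1}\mathbb Z)$. Consider maps
$\hat u(s,\theta)=(s,X(s,\theta),Y(s,\theta))$ from the flat cylinder. Such a map is
harmonic for $g_0$ if
\begin{equation}\label{eq:harm}
 \Delta Y=KY,\qquad \Delta X=-2KY\cdot Y_s-\tfrac12K'Y\cdot Y ,
\end{equation}
and it is conformal if
\begin{equation}\label{eq:conf}
 X_s=\tfrac12\big(|Y_\theta|^2-|Y_s|^2-KY\cdot Y\big),\qquad
 X_\theta=-Y_s\cdot Y_\theta .
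\end{equation}
Suppose that $\Delta Y=KY$. The compatibility condition for \eqref{eq:conf} is
$Y_\theta\cdot(\Delta Y-KY)=0$, so it holds. Differentiating \eqref{eq:conf} also
gives the second equation in \eqref{eq:harm}.

Since $m\ge2$, we can take $Y=a_1(s)\cos\lambda\theta+a_2(s)\sin\lambda\theta$, where
\[
 a_i''=(\lambda^2+K)a_i,\qquad a_i'(0)=0,
\]
and $a_1(0),a_2(0)$ are orthonormal. The period of $X_\theta$ is a multiple of
$a_1'\cdot a_2-a_2'\cdot a_1$. This quantity is constant and vanishes at $s=0$. Hence
\eqref{eq:conf} defines a single-valued function $X$.

The induced metric is $|Y_\theta|^2(ds^2+d\theta^2)$. For fixed $\theta$ we have
\[
 \p_s^2|Y_\theta|^2=2|Y_{\theta s}|^2+2(\lambda^2+K)Y_\theta\cdot Y_\theta\ge0 .
\]
At $s=0$ the function $|Y_\theta|^2$ has value $\lambda^2$ and zero $s$-derivative.
So $|Y_\theta|^2\ge\lambda^2$ everywhere. Thus $\hat u$ is a conformal harmonic
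spacelike immersion, and its mean curvature for $g_0$ is zero.

\emph{Return to the spacetime.}
By Lemma~\ref{lem:runge}(c), which does not require non-degeneracy, there are
spacelike immersions $\hat u_\eps\to\hat u$ with zero mean curvature for $g_\eps$.
Multiplying a metric by a positive constant preserves these properties. So
$u_\eps=\Psi\circ\delta_\eps\circ\hat u_\eps$ has them for $g$. Finally,
$\delta_\eps\circ\hat u_\eps\to(s,0,0)$ in $C^\infty$.
\end{proof}

\begin{cor}\label{cor:curves}
If $\gamma:[0,1]\to M_j$ is a null geodesic with both endpoints in $\Omega$, there
are smooth paths $c_i:[0,1]\to W_j$ with $c_i\to\gamma$ in $C^\infty$.
\end{cor}

\begin{proof}
For small $\eps$ the boundary circles of $u_\eps$ lie in $\Omega$. Apply
Lemma~\ref{lem:dense} to $u_\eps$ with $Z=\{\theta=0\}$, and take a diagonal
sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
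Proposition~\ref{prop:bulk} gives $W_j$ and $F$. The closure of $W_j$ contains all
extremal surfaces by Lemma~\ref{lem:dense}. It contains all null segments with
endpoints in $\Omega$ by Corollary~\ref{cor:curves}.
\end{proof}

\section{Global rigidity}\label{sec:global}

Let $\mathcal L$ be the set of nonzero null vectors with base point in $\Omega$. A
vector $\xi\in\mathcal L$ \emph{returns} if $\exp(s\xi)$ is defined and lies in
$\Omega$ for some $s\ge1$.

\begin{lem}\label{lem:visible}
Let $(M,\Omega)$ be non-trapping, or stationary with compact interior. Then:
\begin{enumerate}
\item[(a)] every point of $M$ equals $\exp\xi$ for some $\xi\in\mathcal L$;
\item[(b)] the returning vectors are dense in the domain of $\exp|_{\mathcal L}$;
\item[(c)] every null geodesic $[0,s_*)\to M\setminus\Omega$ with $s_*<\infty$
extends as a geodesic of $M$ beyond $s_*$.
\end{enumerate}
\end{lem}

\begin{proof}
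In the non-trapping case all three statements follow from the definition. In the
stationary case put $N_0=N\setminus\omega$. By Fermat's principle, the future null
geodesics, parametrized by $t$, are exactly the lifts of the unit speed geodesics
of a Randers metric on $N$; see \cite{CJM}. Past null geodesics correspond to the
reversed Randers metric.

Choose a compact neighbourhood $N_0'\ne N$ of $N_0$. Its boundary is nonempty and
lies in $\omega$. A shortest path in $N_0'$ from $\p N_0'$ to a given point of $N_0$
is a geodesic. Lifting it and translating in $t$ proves (a) outside $\Omega$. For
points of $\Omega$, use a short null segment.

Let $\Phi_t$ be the geodesic flow of the Randers metric, or of its reverse. It
preserves the Liouville measure, which is finite over $N_0$. If (b) fails, there
are $T>0$ and a nonempty open set $B$ of unit vectors over $\omega$ such that
$\Phi_t(B)$ lies over $N_0$ for all $t\ge T$. The sets $\Phi_{kT}(B)$, $k\ge1$, are
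then pairwise disjoint. They lie over $N_0$ and have the same positive measure,
which is impossible.

For (c), the quantity $g(\dot\gamma,\p_t)$ is constant. Since $\dot\gamma$ is null
and $N_0$ is compact, $\dot\gamma$ stays in a compact set modulo translations in
$t$. As $s_*$ is finite, it stays in a compact subset of $TM$, and $\gamma$ extends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $F:W_1\to W_2$ be as in Proposition~\ref{prop:bulk}. Take $\xi\in\mathcal L$ for
which $\exp^1\xi$ is defined, and write $\gamma_j(s)=\exp^j(s\xi)$. By
Lemma~\ref{lem:visible}(b) and Corollary~\ref{cor:curves}, there are paths
$c_i:[0,1]\to W_1$ which converge to $\gamma_1$ in $C^\infty$. In particular, $W_1$
is dense in $M_1$ by Lemma~\ref{lem:visible}(a).

Choose parallel frames along $c_i$ with convergent initial values. The components
of $\dot c_i$ in these frames converge to constants. The path $F\circ c_i$ has the
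same components in the image frame, which is parallel. It also has the same initial
point and frame, because $F=\Id$ on $\Omega$. By continuous dependence for ordinary
differential equations, $F\circ c_i\to\gamma_2$ in $C^1$ on every compact
subinterval of $[0,1]$ on which $\gamma_2$ is defined. Passing to the limit with $F$
or $F^{-1}$, we obtain on such intervals
\begin{equation}\label{eq:rays}
 F(\gamma_1(s))=\gamma_2(s),\quad dF\,\dot\gamma_1(s)=\dot\gamma_2(s)
 \qquad\text{if $\gamma_1(s)\in W_1$ or $\gamma_2(s)\in W_2$.}
\end{equation}

We claim that $\gamma_2$ is defined on all of $[0,1]$. Otherwise its maximal
interval ends at some $s_*\le1$. By Lemma~\ref{lem:visible}(c) there are
$s_k\to s_*$ with $\gamma_2(s_k)\in\Omega$. By \eqref{eq:rays} we have
$\dot\gamma_2(s_k)=\dot\gamma_1(s_k)$. These vectors converge in the tangent bundle
over the common closure $\ol\Omega$. So $\gamma_2$ extends beyond $s_*$, which is a
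contradiction.

Now let $x\in M_1$ and write $x=\exp^1\xi_0$ with $\xi_0\in\mathcal L$. The map
$\exp^1|_{\mathcal L}$ is a submersion. Indeed, it is the time-one geodesic flow on
the bundle of nonzero null vectors, followed by the projection. Hence the vectors
$\xi$ near $\xi_0$ with $\exp^1\xi\in W_1$ form an open dense set. On that set
$\exp^2=F\circ\exp^1$ by \eqref{eq:rays}. By continuity,
$\ker d\exp^1\subset\ker d\exp^2$ near $\xi_0$ in $\mathcal L$. So there is a smooth
map $\tilde F$ near $x$ with $\exp^2=\tilde F\circ\exp^1$. It agrees with $F$ on
$W_1$, and by density it is a local isometry.

These local extensions agree on overlaps, so $F$ extends to a local isometry
$M_1\to M_2$. In the same way $F^{-1}$ extends to $M_2$. By density the two
extensions are inverse to each other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In a strongly causal spacetime, an inextendible causal curve leaves every compact
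set in both directions \cite[Lemma 14.13]{ON}. So both pairs $(M_j,\Omega)$ are
non-trapping, and Theorem~\ref{thm:global} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:riem}]
Let $F$ be the isometry from Theorem~\ref{thm:global}. The Killing fields $F_*\p_t$
and $\p_t$ agree on $\R\times\omega$, and hence everywhere. So $F$ commutes with
time translations. It descends to an isometry of the orbit spaces $(N_j,h_j)$ which
is the identity on $\omega$.
\end{proof}

\appendix
\section{Gluing a catenoidal neck}\label{app:neck}

We prove Proposition~\ref{prop:neck} by the weighted space method for connected
sums; compare \cite{MPP}. There is no balancing condition, because the boundary
values are free.

\subsection*{The approximate surface}
Choose coordinates $(y,\sigma)\in\R^2\times\R^m$ centred at $x$, orthonormal at $x$,
with $P=\{\sigma=0\}$. Choose a unit normal vector $e$ with $P+P'=P+\R e$. The
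catenoid
\[
 C=\{(\cosh s\cos\theta,\ \cosh s\sin\theta,\ se)\}
\]
is extremal in $T_xM$. Every plane in $P+\R e$ other than $P$ is tangent to it, and
so is $P'$. The two halves of $\eps C$ are the graphs of
$h_\pm=\pm\eps\operatorname{arccosh}(|y|/\eps)\,e$. Near $p_\pm$, the surfaces
$\Sigma_\pm$ are graphs of functions $f_\pm=O(|y|^2)$.

Put $r_\eps=\eps^{1/3}$. Define $S_\eps^0$ to be $\eps C$ where $|y|\le r_\eps$.
Interpolate between $h_\pm$ and $f_\pm$ with a cutoff function on
$r_\eps\le|y|\le2r_\eps$, and use $\Sigma_\pm$ elsewhere. The tangent planes stay in
a compact set of spacelike planes.

Let $\rho$ be a weight which equals $|y|$ near the neck and is comparable to one
away from it. We use the same weight on $\eps C$ and on
$\Sigma_\pm\setminus\{p_\pm\}$. Let $\norm{w}_{k,\beta}$ be the supremum over points
$p$ of $\rho(p)^{-\beta}$ times the scale-invariant $C^{k,\alpha}$ norm of $w$ on an
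intrinsic ball about $p$ of radius a small fixed multiple of $\rho(p)$. After
rescaling by $\rho(p)^{-1}$, these balls have uniformly bounded geometry.

Near the neck the rescaled ambient metric is flat up to $O(\rho)$. In the transition
region the rescaled graph functions are
$O(r_\eps+\eps|\log\eps|/r_\eps)=O(r_\eps)$. So the mean curvature $H_\eps$ of
$S_\eps^0$ satisfies $\norm{H_\eps}_{0,0}\le C$. It is supported in
$\{\rho\le2r_\eps\}$, and hence
\begin{equation}\label{eq:error}
 \norm{H_\eps}_{0,-1/2}\le Cr_\eps^{1/2}.
\end{equation}

For a normal section $w$, take the mean curvature of $\exp w$, transport it back in
parallel, and project it to $NS_\eps^0$. The result has the form
$H_\eps+L_\eps w+Q_\eps(w)$, where $L_\eps$ is given by \eqref{eq:jacobi}. The rescaled
displacement $w/\rho$ has size at most $\rho^{1/2}\norm{w}_{2,3/2}$. Thus, for small
$w$ and $w'$,
\begin{equation}\label{eq:quad}
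 \norm{Q_\eps(w)-Q_\eps(w')}_{0,-1/2}\le
 C\big(\norm{w}_{2,3/2}+\norm{w'}_{2,3/2}\big)\norm{w-w'}_{2,3/2},
\end{equation}
with $C$ independent of $\eps$.

\subsection*{The model operators}
We construct right inverses which are bounded from $\norm{\cdot}_{0,-1/2}$ to
$\norm{\cdot}_{2,3/2}$.

On $\Sigma_\pm$ we have $\rho^{-1/2}\in L^3$. So Lemma~\ref{lem:runge}(a) solves
$Lw=f$ with $w\in W^{2,3}\subset C^1$. In isothermal coordinates centred at $p_\pm$,
the Laplacians of the components of $w$ are $O(\rho^{-1/2})$. The Newtonian potential
estimate shows that $w$ differs from its first order Taylor polynomial by
$O(\rho^{3/2})$. Subtract a Jacobi field with the same $1$-jet, chosen linearly by
Lemma~\ref{lem:runge}(b). Rescaled Schauder estimates then give a bounded right
inverse $G_\pm$.

On $C$ the Jacobi operator splits into scalar operators. After multiplication by
$\cosh^2s$, we must solve
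\[
 (\p_s^2+\p_\theta^2+\kappa\sech^2s)w=f,\qquad \kappa\in\{0,2\},
\]
with $f$ and $w$ of size $O(\cosh^{3/2}s)$. For the Fourier modes $|k|\le1$, solve the
ordinary differential equation with zero initial data at $s=0$. Gronwall's inequality
gives the bound, since $3/2>1$ and $\sech^2s$ is integrable.

For the sum of the remaining modes, solve the coercive Dirichlet problem on
$|s|\le S$. Where it is positive, the function $\mu(s)=\norm{w(s,\cdot)}_{L^2}$
satisfies
\[
 \mu''\ge(4-2\sech^2s)\mu-\norm{f(s,\cdot)}_{L^2}.
\]
For $0<\beta<2$ we have
\[
 (\p_s^2-4+2\sech^2s)\cosh^\beta s\le-(2-\beta)\cosh^\beta s .
\]
The maximum principle with $\beta=3/2$ gives a bound independent of $S$. With
$\beta=7/4$ it shows that the solutions converge as $S\to\infty$. Schauder estimates
give a bounded right inverse. By scaling we obtain a right inverse $G_0$ on $\eps C$
with the same norm.

\subsection*{Solving the equation}
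Split a section $f$ on $S_\eps^0$ by cutoff functions as $f_0+f^++f^-$. Here $f_0$ is
supported in $\{\rho\le2\eps^{1/2}\}$, and $f^\pm$ is supported in
$\{\rho\ge\eps^{1/2}\}$ on the corresponding half. Choose cutoffs $\eta_0,\eta_\pm$
which equal one on these sets and are supported in $\{\rho\le\eps^{1/3}\}$ and
$\{\rho\ge\eps^{2/3}\}$ respectively. We take them to be functions of
$\log\rho/\log\eps$, so that $|\rho^k\nabla^k\eta|\le C_k/|\log\eps|$ for $k\ge1$.
Identify the normal bundles with those of the models by projection, and set
\[
 G_\eps f=\eta_0G_0f_0+\eta_+G_+f^++\eta_-G_-f^- .
\]
On the support of each cutoff, the rescaled surface and ambient metric differ from
those of the model by $O(\eps^{1/3}|\log\eps|)$ in every $C^k$ norm. The commutators
with the cutoffs have norm $O(1/|\log\eps|)$. Hence $L_\eps G_\eps-\Id$ tends to zero
in norm, and $L_\eps$ has a uniformly bounded right inverse.

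By \eqref{eq:error}, \eqref{eq:quad} and the contraction principle, the equation
$H_\eps+L_\eps w+Q_\eps(w)=0$ has a solution with
$\norm{w}_{2,3/2}\le Cr_\eps^{1/2}$. Its boundary values are smooth, so it is smooth.
Both $w$ and $\nabla w$ tend to zero uniformly. Therefore $S_\eps=\exp w$ is an
extremal surface with boundary in $\Omega$, and it has the stated convergence
properties. For $q_\eps$ take the point corresponding to a point of $C$ with tangent
plane $P'$. This proves Proposition~\ref{prop:neck}. \qed

\end{document}
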